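# Ewald's conjecture up to a polylogarithmic factor, and the number of toric Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ewald conjectured in 1988 that every smooth Fano polytope of dimension $d$ lies in $[-1,1]^d$ with respect to some lattice basis. The best general bound has been $[-d,d]^d$. We prove that $[-R,R]^d$ suffices with $R=O(\log^3 d)$. We also show that there are at most $\exp(O(d^{3/2}))$ smooth toric Fano varieties of dimension $d$, and we prove a rounding theorem for arbitrary smooth polytopes. These results come from one dimension-free estimate: in the basis given by a uniformly random facet, a fixed vertex has Euclidean length at least $t$ with probability at most $5/t$.

## 1. Introduction

Let $N$ and $M$ be dual lattices of rank $d$. A lattice polytope $P\subset N_{\mathbb R}$ is a *smooth Fano polytope* if $0$ is an interior point and the vertices of every facet form a basis of $N$. Isomorphism classes of these polytopes correspond to isomorphism classes of smooth toric Fano $d$-folds.

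Let $v_1,\dots,v_n$ be the vertices of $P$, and define a norm on $M_{\mathbb R}$ by
$$\|u\|=\max_i|\langle u,v_i\rangle| .$$
Then $P$ is isomorphic to a lattice polytope in $[-R,R]^d$ if and only if $M$ has a basis of vectors of norm at most $R$.

Kreuzer and Nill [KN] classified these polytopes for $d=5$ and used the list to test questions about arbitrary dimension. One of them is Ewald's conjecture [E] that $R=1$ always suffices.

### Previous results

Ewald's conjecture was verified by computer for $d\le5$ in [KN] and for $d\le 7$ by Øbro [Ø2]. In arbitrary dimension it is known for special classes, such as pseudo-symmetric polytopes [E] and the duals of the deeply monotone polytopes of Crespo, Pelayo and Santos [CPS]; see also [T]. The best bound I know that holds for all $P$ is Øbro's $R=d$ [Ø1, §3].

Let $\mathcal F(d)$ be the number of isomorphism classes in dimension $d$. It is known for $d\le9$, where $\mathcal F(9)=8\,229\,721$ (see [CPS]). Its asymptotic behaviour is unknown [Mo]. A direct count from the inequalities in [Ø1, §3] gives $\log\mathcal F(d)=O(d^2)$, and I know of no better published bound.

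### New results

Throughout, $C$ and $c$ denote positive absolute constants, which may change from line to line.

**Theorem A.** *Every smooth Fano polytope of dimension $d\ge2$ is isomorphic to a lattice polytope in $[-R,R]^d$ with $R\le C\log^3d$.*

*Moreover, for every $\varepsilon>0$ there is a lattice basis in which at least $(1-\varepsilon)d$ of the coordinates are bounded on the polytope by a constant depending only on $\varepsilon$.*

Ewald's conjecture itself, $R=1$, remains open.

**Theorem B.** $\;(1-o(1))\,d\log d\le\log\mathcal F(d)\le Cd^{3/2}$.

The lower bound in Theorem B is elementary; the contribution is the upper bound.

Theorem A rests on a rounding theorem that needs no Fano hypothesis. A lattice polytope $Q\subset M_{\mathbb R}$ is *smooth* if at each vertex the primitive inner facet normals form a basis of $N$. The dual $P^*=\{u:\langle u,v_i\rangle\ge-1\text{ for all }i\}$ of a smooth Fano polytope is smooth.

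**Theorem C.** *Let $Q$ be a smooth lattice polytope of dimension $d\ge1$ with primitive inner facet normals $v_1,\dots,v_n$. Let $x\in Q$ be a real point whose lattice distances $x_i$ from the facets are all at least $s\ge1$. Then for every $\theta\in M_{\mathbb R}$ there is $m\in M$ with*
$$|\langle m-\theta,v_i\rangle|\le \frac{C\log^3 n}{\sqrt s}\,x_i\qquad\text{for all }i .$$

*In particular, for a smooth Fano polytope of dimension $d\geq 2$, the covering radius $\mu(P)=\max_\theta\min_{m\in M}\|m-\theta\|$ is at most $C\log^3d$. For infinitely many $d$ there are examples with $\mu(P)\ge c\log d/\log\log d$.*

Thus the worst covering radius really is polylogarithmic. The examples give no lower bound for $R$ in Theorem A.

Oda's conjecture predicts, in particular, that every lattice point of $2Q$ is a sum of two lattice points of $Q$. This is known in dimension three [CL], and for polytopes whose edge lengths are at least quadratic in $d$ [G]. Nill's generalization of Ewald's conjecture predicts that $Q\cap-Q$ contains a lattice basis whenever $0$ is interior to $Q$ (see [CPS]). Theorem C gives partial results on both.

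**Corollary D.** *Let $Q$ be a smooth lattice polytope with $n$ facets.*

1. *A lattice point of $2Q$ whose lattice distance from each facet of $2Q$ is either $0$ or at least $C\log^6n$ is a sum of two lattice points of $Q$.*
2. *If $0\in Q$ has lattice distance at least $C\log^6 n$ from every facet, then the lattice points of $Q\cap-Q$ generate $M$.*

In Section 7 we also record that the maximal degree of an invariant curve is $\exp(\Theta(d))$ and that the maximal anticanonical degree is $\exp(\Theta(d^2))$. The growth of both quantities is asked about in [KN, §4].

### Tools

Besides standard facts, the proofs use two published theorems. For a lattice $\Gamma$ in a Euclidean space, $\det\Gamma$ denotes its covolume in its span, with $\det\{0\}=1$.

**Casagrande's bound** [C]. *A smooth Fano $d$-polytope has at most $3d$ vertices.*

**Reverse Minkowski theorem** (Regev and Stephens-Davidowitz [RS]). *Let $\Lambda$ be a Euclidean lattice of rank $d$ such that $\det\Gamma\ge1$ for every sublattice $\Gamma$. Then, with $\eta=10(\log d+2)$,*
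$$\sum_{w\in\Lambda}\exp(-\pi\eta^2|w|^2)\le\tfrac32 .$$

Section 2 shows that the facet normals of a smooth polytope are short in the basis at a random vertex. Section 3 combines these random bases into one Euclidean norm to which the reverse Minkowski theorem applies. Section 4 deduces Theorem C. A small covering radius gives short generators, but not automatically a short basis; Section 5 constructs the basis.

## 2. Coordinates at a random vertex

Let $Q$, $x$ and $s$ be as in Theorem C. Let $y_i$ be the affine function with linear part $v_i$ that vanishes on the $i$-th facet. Thus $y_i\ge0$ on $Q$ and $x_i=y_i(x)$.

For a vertex $p$ of $Q$, put $I(p)=\{j:y_j(p)=0\}$. Let $(e_{p,j})_{j\in I(p)}$ be the basis of $M$ dual to $(v_j)_{j\in I(p)}$. These are the primitive edge directions at $p$. For $v\in N_{\mathbb R}$ put
$$|v|_p^2=\sum_{j\in I(p)}\langle e_{p,j},v\rangle^2 .$$
So $|v|_p$ is the Euclidean length of $v$ in the basis $(v_j)_{j\in I(p)}$.

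Choose $p$ at random with probability $\nu(p)$ proportional to $\prod_{j\in I(p)}x_j^{-1}$. If $Q=P^*$ and $x=0$, this amounts to choosing a uniformly random facet of $P$.

The numbers $\nu(p)$ are the Wachspress coordinates of $x$ [Wa]. Identity (1) below is a form of the known relation between these coordinates and Izmestiev's matrix [I, Wi]. We combine it with the fact that lattice edges have length at least one.

**Lemma 1.** *We have $\mathbb E\,p=x$, and for all $i$ and all $t>0$,*
$$\Pr\bigl(|v_i|_p\ge t\bigr)\le\frac{5x_i}{t\sqrt s}.$$

*Proof.* Let $q=p+\ell e_{p,j}$ be a vertex adjacent to $p$, so that $\ell$ is a positive integer. Put $\kappa(p,q)=\nu(p)x_j/\ell$. This is proportional to $\ell^{-1}\prod_{k\in I(p)\cap I(q)}x_k^{-1}$, so $\kappa(p,q)=\kappa(q,p)$. Since $x-p=\sum_{j\in I(p)}x_je_{p,j}$, we have
$$\sum_{q\sim p}\kappa(p,q)(q-p)=\nu(p)(x-p).\tag{1}$$
Summing over $p$ and using symmetry gives $\mathbb E\,p=x$.

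Put $y=y_i$, $\tau=t\sqrt s$ and $g=\min(y,2\tau)$. Pair (1) with $v_i$, multiply by $g(p)$, sum over $p$, and symmetrize. With the sum running over ordered pairs of adjacent vertices, this gives
$$\sum_{(p,q)}\kappa(p,q)\bigl(y(q)-y(p)\bigr)\bigl(g(q)-g(p)\bigr)=2\,\mathbb E\bigl[(y-x_i)g\bigr]\le4\tau\,\mathbb E\,y=4\tau x_i.\tag{2}$$
Every term on the left is nonnegative.

Suppose $y(p)\le\tau$, and write $a_j=\langle e_{p,j},v_i\rangle$. For $q=p+\ell e_{p,j}$ we have
$$|y(q)-y(p)|=\ell|a_j|,\qquad |g(q)-g(p)|\ge\min(\ell|a_j|,\tau)\ge\min(|a_j|,\tau).$$
Hence the terms of (2) with first vertex $p$ sum to at least
$$\nu(p)\sum_jx_j\min(a_j^2,\tau^2)\ \ge\ \nu(p)\,s\min(|v_i|_p^2,\tau^2).$$
Since $\tau\ge t$, it follows that
$$\Pr\bigl(y(p)\le\tau,\ |v_i|_p\ge t\bigr)\le\frac{4\tau x_i}{st^2}=\frac{4x_i}{t\sqrt s}.$$
Markov's inequality gives $\Pr(y(p)>\tau)\le x_i/(t\sqrt s)$. Adding the two bounds proves the lemma. ∎

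In the Fano case, Lemma 1 reads
$$\Pr(|v_i|_p\ge t)\le5/t.\tag{3}$$

## 3. From random bases to one Euclidean norm

**Proposition 2.** *Let $w_1,\dots,w_n$ span $N_{\mathbb R}$. Let $A:N\to\mathbb Z^d$ be a random isomorphism, taking finitely many values, with $\mathbb E|Aw_i|\le L$ for all $i$. Then there is a Euclidean norm on $N_{\mathbb R}$ in which every sublattice of $N$ has determinant at least $1$ and*
$$|w_i|\le2L\sqrt{1+\log_2d}\qquad\text{for all }i.$$

Only first moments are available, so we cannot simply average the quadratic forms $|A\,\cdot\,|^2$. We instead maximize a determinant, as in the John and Lewis positions, and then halve the rank repeatedly. Similar decompositions are used in [DR, RR].

*Proof.* **Step 1.** Let $\Lambda\subset N$ be a sublattice of rank $k\ge1$, with span $E$. We construct a positive semidefinite quadratic form $q_\Lambda$ on $N_{\mathbb R}$, definite on $E$, such that $q_\Lambda(w_i)\le4L^2$ for all $i$ and
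$$\det\nolimits_{q_\Lambda}\Gamma\ge(2r/k)^r\quad\text{for every sublattice }\Gamma\subset\Lambda\text{ of rank }r\ge1.\tag{4}$$

Let $\mathcal T$ be the set of linear maps $T:N_{\mathbb R}\to\mathbb R^k$ with $|Tw_i|\le L$ for all $i$. It is compact and convex, with nonempty interior. Choose $T\in\mathcal T$ maximizing $|\det(T|_E)|$. Then $T|_E$ is invertible, and we use it to identify $E$ with Euclidean $\mathbb R^k$.

For $T'\in\mathcal T$ and $0\le\epsilon\le1$, maximality gives $\det((1-\epsilon)I+\epsilon T'|_E)\le1$. Differentiating at $\epsilon=0$ gives
$$\operatorname{tr}(T'|_E)\le k.\tag{5}$$

Let $\Gamma\subset\Lambda$ have rank $r\geq1$ and span $V$. Take the polar decomposition $A|_V=U_AS_A$, where $S_A$ is positive definite on $V$ and $U_A:V\to\mathbb R^d$ is an isometric embedding. Since $A\Gamma\subset\mathbb Z^d$,
$$\det S_A\cdot\det\Gamma=\det(A\Gamma)\ge1.$$
Define $T'=\mathbb E[U_A^*A]:N_{\mathbb R}\to V\subset\mathbb R^k$. It belongs to $\mathcal T$, because $|T'w_i|\le\mathbb E|Aw_i|\le L$. Its image lies in $V$, so its trace on $E$ equals its trace on $V$. By (5) and the inequality of arithmetic and geometric means,
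$$k\ge\operatorname{tr}(T'|_V)=\mathbb E\operatorname{tr}S_A\ge r(\det\Gamma)^{-1/r}.$$
So $q_\Lambda(w)=4|Tw|^2$ satisfies (4).

**Step 2.** Put $\Lambda_0=N$. Given $\Lambda_j\ne0$, put $q_j=q_{\Lambda_j}$, and let $\Lambda_{j+1}$ be a sublattice of $\Lambda_j$ of least $q_j$-determinant, where the zero lattice is allowed. The minimum exists because determinants are lengths of vectors in the exterior powers of $\Lambda_j$.

The lattice $\Lambda_{j+1}$ is primitive in $\Lambda_j$ and has determinant at most $1$. By (4), its rank is at most half the rank of $\Lambda_j$. Therefore $\Lambda_h=0$ for some $h\le1+\log_2d$.

Put $q=q_0+\dots+q_{h-1}$. This form is positive definite, and $q(w_i)\le4hL^2$.

Let $\Gamma\subset N$ be any sublattice, and put $\Gamma_j=\Gamma\cap\Lambda_j$. Then
$$\frac{\det_q\Gamma_j}{\det_q\Gamma_{j+1}}\ \ge\ \frac{\det_{q_j}\Gamma_j}{\det_{q_j}\Gamma_{j+1}}\ \ge\ \frac{\det_{q_j}(\Gamma_j+\Lambda_{j+1})}{\det_{q_j}\Lambda_{j+1}}\ \ge\ 1.$$
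Indeed, each ratio is the determinant of a quotient lattice in its quotient norm. The first inequality follows from $q\ge q_j$. The second holds because the isomorphism $\Gamma_j/\Gamma_{j+1}\to(\Gamma_j+\Lambda_{j+1})/\Lambda_{j+1}$ does not increase quotient norms. The third is the minimality of $\Lambda_{j+1}$. Multiplying over $j$ gives $\det_q\Gamma\ge1$. ∎

## 4. Rounding

*Proof of the upper bounds in Theorem C.* Put $w_i=\sqrt s\,v_i/x_i$. By Lemma 1, $\Pr(|w_i|_p\ge t)\le5/t$. So the event $\mathcal G$ that $|w_i|_p<10n$ for all $i$ has probability at least $1/2$, and
$$\mathbb E\bigl[\,|w_i|_p\mid\mathcal G\,\bigr]\le2\int_0^{10n}\min(1,5/t)\,dt=10(1+\log 2n).$$
Apply Proposition 2 to the coordinate map at $p$, conditioned on $\mathcal G$. Since $d<n$, we obtain a Euclidean norm in which $|w_i|\le C\log^{3/2}n$ and every sublattice of $N$ has determinant at least $1$. Use this norm to identify $M_{\mathbb R}$ with $N_{\mathbb R}$.

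The rest is a standard discrete Gaussian argument, going back to Banaszczyk [B]. Put $\eta=10(\log d+2)$ and
$$f(\theta)=\sum_{m\in M}\exp(-\pi|m-\theta|^2/\eta^2).$$
By Poisson summation, $f(\theta)$ is a positive constant times
$$1+\sum_{w\in N\setminus\{0\}}\exp(-\pi\eta^2|w|^2)\cos(2\pi\langle\theta,w\rangle).$$
By the reverse Minkowski theorem, this expression lies in $[1/2,3/2]$. Hence any two values of $f$ differ by a factor of at most $3$.

Fix $\theta$, and choose $m\in M$ with probability $\exp(-\pi|m-\theta|^2/\eta^2)/f(\theta)$. Completing the square gives, for every vector $z$,
$$\mathbb E\exp(2\pi\langle m-\theta,z\rangle)=\exp(\pi\eta^2|z|^2)\,\frac{f(\theta+\eta^2z)}{f(\theta)}\le3\exp(\pi\eta^2|z|^2).$$
Taking $z=\pm\lambda w_i/(\eta|w_i|)$ and applying Markov's inequality, we get
$$\Pr\bigl(|\langle m-\theta,w_i\rangle|\ge\lambda\eta|w_i|\bigr)\le6\exp(-\pi\lambda^2).$$
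For $\lambda=\sqrt{\log 6n}$, these $n$ probabilities sum to less than $1$. So some $m\in M$ satisfies
$$|\langle m-\theta,w_i\rangle|\le\lambda\eta|w_i|\le C\log^3n\qquad\text{for all }i.$$
This is the first assertion. For the bound on $\mu(P)$, take $Q=P^*$, $x=0$ and $s=1$, and use $n\le3d$. ∎

*Proof of Corollary D.* (1) Let $z$ be the lattice point, and let $G$ be the face of $Q$ with $x=z/2$ in its relative interior. If $G$ is a vertex, then $z=x+x$. Otherwise $G$ is a smooth polytope in its affine lattice, with at most $n$ facets. By smoothness, the lattice distances to its facets are restrictions of functions $y_i$ that do not vanish at $x$.

Apply Theorem C to $G$ with $\theta=x$. If the constant in the corollary is large enough, we obtain a lattice point $m$ in the affine span of $G$ with $|y_i(m)-y_i(x)|\le y_i(x)$ for every facet of $G$. Then $m$ and $z-m=2x-m$ both lie in $G$.

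(2) Put $K=Q\cap-Q$. By Theorem C with $x=0$, the lattice translates of $\frac12K$ cover $M_{\mathbb R}$. They form a locally finite closed cover of a connected space, so their intersection graph is connected. The centres of two intersecting translates differ by an element of $K\cap M$. ∎

## 5. A short basis: proof of Theorem A

Take $Q=P^*$ and $x=0$. For a vertex $p$ of $Q$ and $t\ge2$, define
$$h_t(p)=\sum_{i:\ |v_i|_p>t}\log_2\bigl(1+|v_i|_p^2\bigr).$$
By (3) and $n\le3d$, there is an absolute constant $C_1$ with
$$\mathbb E\,h_t\le3d\sum_{k\ge0}\frac5{2^kt}\log_2(1+4^{k+1}t^2)\le C_1d\,\frac{\log t}t.\tag{6}$$

Given $p$, identify $M$ with $\mathbb Z^d$ using the edge directions $e_1,\dots,e_d$ at $p$. The coordinate functions are among the $v_i$, so $\|u\|_\infty\le\|u\|$. Define the linear map
$$\Psi_t(u)=\bigl(\langle u,v_i\rangle\bigr)_{i:\ |v_i|_p>t}.$$
The $\ell_1$-norm of an integer vector is at most its squared Euclidean norm. This gives two facts.

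**(a)** The map $\Psi_t$ takes at most $2^{h_t(p)}$ values on $\{0,1\}^d$.

**(b)** If $u\in\{0,\pm1\}^d$ and $\Psi_t(u)=0$, then $\|u\|\le t^2$.

We first show that most vectors of a basis can be made short.

**Lemma 3.** *Let $D\subset\{1,\dots,d\}$. There is $J\subset D$ with $|J|\le h_t(p)$ such that $\mathbb Z^D$ has a basis consisting of the vectors $e_j$, $j\in J$, and vectors of norm at most $t^2$.*

*Proof.* Choose $J\subset D$ maximal such that $\Psi_t$ is injective on $\{0,1\}^J$. By (a), $|J|\le h_t(p)$.

For $j\in D\setminus J$, two distinct vectors in $\{0,1\}^{J\cup\{j\}}$ have the same image. They differ in coordinate $j$, by injectivity on $\{0,1\}^J$. Their difference, with a suitable sign, lies in $e_j+\mathbb Z^J$ and has norm at most $t^2$ by (b). Replace $e_j$ by this difference. ∎

The second assertion of Theorem A follows. Choose $t\ge 2$ with $C_1\log t/t\le\varepsilon$, choose $p$ with $h_t(p)\le\varepsilon d$ using (6), and take $D=\{1,\dots,d\}$.

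We turn to the first assertion. By (3), with probability at least $1/2$ we have $|v_i|_p<30d$ for all $i$. For such $p$,
$$\|e_j\|<30d\qquad\text{for all }j.\tag{7}$$
This settles bounded $d$, so assume that $d$ is large.

Fix an absolute constant $t_0\ge2$ with $5C_1\log t_0/t_0\le1/10$, and put $t_1=(\log d)^{3/2}$. For each $t$, the probability that $h_t$ exceeds five times the bound in (6) is at most $1/5$. Since $\frac12+\frac15+\frac15<1$, we can fix a vertex $p$ satisfying (7) and
$$h_{t_0}(p)\le d/10,\qquad h_{t_1}(p)\le 5C_1d\,\frac{\log t_1}{t_1}=o(d/\log d).\tag{8}$$

**Step 1: spare basis vectors.** By (a) and (8), some fibre $\mathcal A\subset\{0,1\}^d$ of $\Psi_{t_0}$ satisfies
$$|\mathcal A|\ge2^{0.9d}>\sum_{j\le d/4}\binom dj.$$
By the Sauer–Shelah lemma, there is a set $S$ of more than $d/4$ coordinates such that $\mathcal A$ projects onto $\{0,1\}^S$.

Taking differences of elements of $\mathcal A$ and using (b), we see that every vector in $\{0,\pm1\}^S$ has a lift to $M$ of norm at most $t_0^2$. Every $a\in\mathbb Z^S$ is a sum of $\|a\|_\infty$ vectors in $\{0,\pm1\}^S$. Therefore
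$$\text{every }a\in\mathbb Z^S\text{ has a lift to }M\text{ of norm at most }t_0^2\|a\|_\infty.\tag{9}$$
Choose such lifts of the $|S|$ unit vectors, and call them the *spare vectors*. Put
$$M'=\{u\in M:u_j=0\text{ for all }j\in S\}.$$
The spare vectors together with any basis of $M'$ form a basis of $M$.

**Step 2: rounding inside $M'$.** Let $\theta\in M'_{\mathbb R}$, and choose $m\in M$ with $\|m-\theta\|\le\mu(P)$. Then $|m_j|\le\mu(P)$ for $j\in S$. Subtracting the lift (9) of $m|_S$ gives a point of $M'$ whose distance from $\theta$ is at most
$$\mu':=(1+t_0^2)\mu(P)\le C\log^3d.$$

**Step 3: a basis with few long vectors.** Apply Lemma 3 with $t=t_1$ and with $D$ the complement of $S$. We obtain a basis of $M'$ consisting of vectors of norm at most $\log^3d$ and *exceptional* vectors $e_j$, $j\in J$.

Put $H=\lceil\log_2(30d)\rceil$. By (8), $|J|H\le d/4<|S|$ for large $d$. We can therefore assign $H$ spare vectors to each exceptional vector, using no spare vector twice.

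**Step 4: removing the long vectors.** Let $e$ be an exceptional vector, and let $f_1,\dots,f_H$ be its spare vectors. Put $b_0=e$. By Step 2, choose $b_r\in M'$ with
$$\|b_r-2^{-r}e\|\le\mu'\qquad(1\le r\le H).$$
Put $g_r=b_r-2b_{r+1}$ for $0\le r<H$, and $g_H=b_H$. These vectors lie in $M'$. Using (7) for $g_H$, we have
$$\|g_r\|\le3\mu'+1,\qquad\sum_{r=0}^H2^rg_r=e.$$
With $f_0=f_{H+1}=0$, define
$$u_r=g_r+f_r-2f_{r+1}\qquad(0\le r\le H).$$
Then $\|u_r\|\le3\mu'+1+3t_0^2$. The spare vectors telescope, so $\sum_r2^ru_r=e$.

For each exceptional vector $e$, replace the $H+1$ basis vectors $e,f_1,\dots,f_H$ by $u_0,\dots,u_H$. The result is a list of $d$ vectors of norm at most $C\log^3d$. Let $M''$ be the subgroup they generate.

The group $M''$ contains every exceptional vector, so it contains $M'$. It therefore contains every $g_r$. It then contains $f_H=u_H-g_H$ and, by downward induction, every $f_r=u_r-g_r+2f_{r+1}$. Hence $M''=M$. Since $d$ generators of a lattice of rank $d$ form a basis, Theorem A follows. ∎

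## 6. Counting: the upper bound in Theorem B

For $k\ge0$, let $\beta_k$ be the number of vectors in $\mathbb Z^d$ of Euclidean length at most $2^k$. Such vectors have $\ell_1$-norm at most $4^k$. Splitting them into positive and negative parts gives
$$\beta_k\le\binom{4^k+2d}{2d}.$$
Put $\rho_k=\min\bigl(2^k/\sqrt{2d},\ \sqrt{2d}/2^k\bigr)$. The inequality $\binom{a+b}a\le(6b/a)^a$ for $1\le a\le b$ gives
$$2^{-k}\log\beta_k\le\sqrt{2d}\,\rho_k\log(6/\rho_k^2).$$
The numbers $\rho_k$ form two geometric progressions in $(0,1]$ with ratio $1/2$. Therefore
$$\sum_{k\ge0}2^{-k}\log\beta_k\le C\sqrt d.\tag{10}$$

For $z\in\mathbb Z^d$, let $k(z)$ be the least $k\ge0$ with $|z|\le2^k$. Give $z$ the weight
$$\omega(z)=2^{-k(z)-1}/\beta_{k(z)}.$$
Then $\sum_z\omega(z)\le1$.

Let $P$ be a smooth Fano polytope. Let $z_1,\dots,z_n\in\mathbb Z^d$ be its vertices, written in the basis given by a uniformly random facet. By (3), $\Pr(k(z_i)=k)\le10\cdot2^{-k}$. By (10) and $n\le3d$,
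$$\mathbb E\sum_{i=1}^n\log\frac1{\omega(z_i)}\le30d\sum_{k\ge0}2^{-k}\bigl((k+1)\log2+\log\beta_k\bigr)\le Cd^{3/2}.$$
So every isomorphism class is represented by a tuple $(z_1,\dots,z_n)$ with $n\le3d$ and
$$\prod_i\omega(z_i)\ge\exp(-Cd^{3/2}).$$
For each $n$, these products sum to at most $1$ over all $n$-tuples. Hence $\mathcal F(d)\le3d\exp(Cd^{3/2})$. ∎

## 7. Lower bounds and degrees

### Towers

Our examples are the familiar towers of projective bundles. Let $B_1,\dots,B_m$ be disjoint finite sets of size at least $2$, called *blocks*, with union $B$. For $b\in B_1\cup\dots\cup B_{j-1}$, choose integers $g_{jb}\ge0$ such that
$$c_j:=|B_j|-\sum_bg_{jb}>0.$$
Let
$$M=\Bigl\{u\in\mathbb Z^B:\ \sum_{a\in B_j}u_a=\sum_bg_{jb}u_b\ \text{ for all }j\Bigr\},$$
and let $v_a\in N$ be the coordinate functions. In the coordinates $y_a=u_a+1$, the polytope $Q=\{u\in M_{\mathbb R}:u_a\ge-1\text{ for all }a\}$ is given by
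$$y\ge0,\qquad\sum_{a\in B_j}y_a=c_j+\sum_bg_{jb}y_b.$$

Every block has positive sum, and a vertex has at most $m$ nonzero coordinates. Thus a vertex has exactly one nonzero coordinate in each block. Conversely, each choice of one coordinate per block gives a unitriangular system with a positive integer solution, and the remaining $v_a$ form a basis of $N$.

So $P=\operatorname{conv}(v_a:a\in B)$ is a smooth Fano polytope of dimension $\sum_j(|B_j|-1)$. Its minimal non-faces are the blocks.

### The lower bound in Theorem B

Let $d$ be large, and put $k=\lceil\log d\rceil$ and $m=\lfloor d/k\rfloor$. Take $m$ blocks of size $k+1$, each with a marked element. For each $j>k$, choose a $k$-element set $T_j\subset\{1,\dots,j-1\}$. Put $g_{jb}=1$ if $b$ is the marked element of a block indexed by $T_j$, and let all other $g_{jb}$ be zero. To reach dimension $d$, add $d-km$ blocks of size $2$ with zero coefficients.

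The polytope determines its blocks. It also determines the relations $\sum_{a\in B_j}v_a=\sum_bg_{jb}v_b$, because the right side is the unique expression of the left side as a positive combination of the vertices of a face. So it determines the family $(T_j)$ up to relabelling the $m$ large blocks. Therefore
$$\mathcal F(d)\ge\frac1{m!}\prod_{j=k+1}^m\binom{j-1}k\ge\frac1{m!}\left(\frac{(m-1)!}{k^{m-1}}\right)^{k}=\exp\bigl((1-o(1))\,d\log d\bigr).\qquad∎$$

### The lower bound in Theorem C

The construction is modelled on Hoffman's tree example in discrepancy theory (see [Ma]). Let $h\ge2$ and $k=2h$, and take the complete $k$-ary tree of depth $h$. The children of each internal node $b$ form a block, with relation
$$\sum_{a\text{ child of }b}u_a=(k-1)u_b,$$
where $u_{\mathrm{root}}=0$. This tower has dimension $d=k^h-1$.

Choose $\theta\in M_{\mathbb R}$ from the root downwards, so that $\theta_a\in r/2+\mathbb Z+[-\frac18,\frac18]$ for every node $a$ of depth $r$. This is possible because $k\ge4$, so every real number is a sum of $k$ numbers from this set.

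Let $u\in M$ and $\delta=u-\theta$. We claim that for every $r\le h$ some node $b$ of depth $r$ has $\delta_b\ge r/2-1/8$. This holds at the root. If it holds at a node $b$ of depth $r<h$, then some child $a$ of $b$ satisfies
$$\delta_a\ge\Bigl(1-\frac1k\Bigr)\Bigl(\frac r2-\frac18\Bigr)>\frac r2-\frac38.$$
Since $\delta_a\in(r+1)/2+\mathbb Z+[-\frac18,\frac18]$, this forces $\delta_a\ge(r+1)/2-1/8$, proving the claim. Hence
$$\mu(P)\ge h/2-1/8\ge c\log d/\log\log d.\qquad∎$$

### Degrees

Let $w(d)$ be the largest anticanonical degree of an invariant curve on a smooth toric Fano $d$-fold $X$, and let $\Delta(d)$ be the largest value of $(-K_X)^d$. These are the largest lattice length of an edge and the largest normalized volume of a polytope $Q=P^*$. For earlier bounds and examples, see [KN, §4] and the work of Debarre cited there.

**Proposition 4.** *For all $d\geq1$,*
$$2^{d/2}\le w(d)\le8^d,\qquad 2^{d^2/8}\le\Delta(d)\le d!\,8^{d^2}.$$

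*Proof.* The polytope $Q$ has at most $2^n\le8^d$ vertices. By Lemma 1, each $y_i$ has average $1$ over them. So $0\le y_i\le8^d$ on $Q$. In the coordinates at any vertex, $Q$ therefore lies in a cube of side $8^d$. This gives both upper bounds.

For the lower bounds, take $m=\lceil d/2\rceil$ blocks of size $3$, except that the first has size $2$ if $d$ is odd. Mark one element in each block. Put $g_{jb}=2$ for the marked element $b$ of $B_{j-1}$, and let all other coefficients be zero.

At the vertex supported on the marked elements, the $j$-th block has sum at least $2^j$. An edge that changes the choice in this block has that sum as its lattice length. So $w(d)\ge2^m$. The simplex spanned by the edges at this vertex has normalized volume equal to the product of their lengths, which is at least $2^{m(m+1)/2}$. ∎
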